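\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsthm,amsmath,a4wide,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}

\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\R}{{\mathbb{R}}}
\newcommand{\C}{{\mathbb{C}}}
\newcommand{\tf}{{\tilde\varphi}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\lcm}{lcm}

\begin{document}

\title{Displaceability and the contact Conley conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the contact Conley conjecture for prequantization bundles over weakly
monotone symplectic manifolds: if no sphere in the base has both positive area
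and positive Chern number, then every Reeb flow, degenerate or not, has
infinitely many simple closed orbits. The same holds on the Brieskorn manifolds
$\Sigma(a_0,\ldots,a_n)$ with $\sum_j 1/a_j\leq 1$.
\end{abstract}

\maketitle

\section{Introduction}

A closed cooriented contact manifold $(\Sigma,\xi)$ has the \emph{Conley
property} if the Reeb flow of every contact form for~$\xi$ has infinitely many
simple closed orbits. Throughout, $\dim\Sigma=2n-1\geq 3$.
A \emph{prequantization bundle} over a closed connected symplectic manifold
$(B,\omega)$ is a principal $\R/\Z$-bundle $\pi\colon\Sigma\to B$ with a
connection form $\alpha_0$ such that $d\alpha_0=\pi^*\omega$, endowed with the
contact structure $\ker\alpha_0$. Irrational ellipsoids show that the Hopf
bundle does not have the Conley property.

The Hamiltonian Conley conjecture was proved by Hingston~\cite{H} for tori and by
Ginzburg~\cite{G} for symplectically aspherical manifolds. In the form
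established by Ginzburg and G\"urel~\cite{GG4}, it says that every Hamiltonian
diffeomorphism of~$B$ has infinitely many periodic points provided that
\begin{equation}\label{eq:star}
\text{no class $A\in\pi_2(B)$ satisfies both $\omega(A)>0$ and $c_1(A)>0$.}
\end{equation}
This includes Calabi--Yau and negative monotone manifolds. The \emph{contact
Conley conjecture}, see \cite{GGM,GG3}, asks whether prequantization bundles over
such manifolds have the Conley property. Ginzburg, G\"urel and
Macarini~\cite{GGM} found infinitely many orbits when $B$ is aspherical,
$c_1(\xi)$ is atoroidal, and the contact form has no contractible orbits of
certain low indices. Ginzburg and Shon~\cite{GS} treated non-degenerate forms
over aspherical bases without contact homology. In dimension three the
conjecture follows from~\cite{CHHL}. We know of no earlier result for
simply-connected bases.

In related work, Frauenfelder, Schlenk and van
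Koert~\cite{FSvK} read off the asymptotic behaviour of symplectic homology,
in particular its mean Euler characteristic, from a periodic Reeb flow, and show
that it conflicts with displaceability. One of their tools is the following
relation between the Conley--Zehnder index and the mean index~$\Delta$. If $z$ is
a periodic orbit of a Hamiltonian in dimension~$2n$, and $x$ is a nearby
non-degenerate orbit of a sufficiently small perturbation, then
\begin{equation}\label{eq:index}
|\mu_{CZ}(x)-\Delta(z)|\,\leq\, n,
\end{equation}
and the inequality is strict unless all Floquet multipliers of~$z$ equal~$1$;
see \cite[Lemma~3.4]{SZ} and~\cite{GG1}.

A symplectic manifold of dimension $2m$ is \emph{weakly monotone} if no spherical
class $A$ with $\omega(A)>0$ has $3-m\leq c_1(A)<0$. Our main result is the
following.

\medskip
\textbf{Theorem~A. }
{\it
Let $(B,\omega)$ be weakly monotone and satisfy~\eqref{eq:star}. Then every
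prequantization bundle over~$B$ has the Conley property. More precisely, each of
its Reeb flows has infinitely many simple closed orbits whose projections have
finite order in~$\pi_1(B)$.
}

\medskip
Both hypotheses hold whenever $\omega$ or $c_1$ vanishes on $\pi_2(B)$. In the
presence of a filling, weak monotonicity is not needed and the base may be an
orbifold. We write $SH^*(W)$ for the symplectic cohomology ring with
$\Z_2$-coefficients, graded so that the unit has degree zero. If a Reeb flow is
periodic, $\mu_P$ denotes the mean index of its principal orbits.

\medskip
\textbf{Theorem~B. }
{\it
Let $W$ be a Liouville domain of dimension $2n\geq4$ with a trivialization of its
canonical bundle. Then $\partial W$ has the Conley property in each of the
following cases.
\begin{itemize}
\item[{\rm (i)}] $SH^0(W)$ is infinite-dimensional.
\item[{\rm (ii)}] For some $d>0$, the group $SH^d(W)$ contains a class that is not
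nilpotent.
\item[{\rm (iii)}] $\partial W$ is connected and carries a periodic Reeb flow with
$\mu_P\leq0$.
\end{itemize}
}

\medskip
The Brieskorn manifold $\Sigma(a_0,\ldots,a_n)$ is the link of the singularity
$z_0^{a_0}+\ldots+z_n^{a_n}=0$, with its natural contact structure.

\medskip
\textbf{Corollary~C. }
{\it
If $n\geq2$ and $\sum_j 1/a_j\leq1$, then $\Sigma(a_0,\ldots,a_n)$ has the Conley
property. More generally, so does the link of every isolated weighted homogeneous
hypersurface singularity in $\C^{n+1}$ whose degree is at least the sum of the
weights.
}

\medskip
Many of these manifolds are homeomorphic to spheres. If $\sum_j1/a_j<1$, the
Betti numbers of their symplectic homology are bounded, cf.~\cite{FSvK}, so
McLean's Gromoll--Meyer theorem~\cite{M} does not apply. The condition on the
exponents cannot be dropped, because Ustilovsky's spheres $\Sigma(p,2,\ldots,2)$
carry Reeb flows with finitely many simple closed orbits~\cite{U}.

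\begin{remark}
Let $Q$ be a closed connected oriented manifold of dimension $n\geq2$ with a
circle action whose orbits have infinite order in $\pi_1(Q)$. The iterates of the
action give sections of the evaluation map of the free loop space~$LQ$, and they
lie in different components. Hence $SH^0(T^*Q)\cong H_n(LQ;\Z_2)$, see~\cite{AS},
is infinite-dimensional, and the unit cotangent bundle has the Conley property.
For non-degenerate flows and homologically non-trivial circle actions, compare
Pellegrini~\cite{P}.
\end{remark}

The mean Euler characteristic leads to finite lower bounds for the number of
orbits, see for instance~\cite{AM}. To get infinitely many, we use
another average, the \emph{mean action} of a class. It is
shown in~\cite{FSvK} that for an index-negative flow the
inequality~\eqref{eq:index} leaves no orbit that could kill the unit. For the same
reason no orbit can kill the powers of the class of the principal orbits. If
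another Reeb flow had only finitely many simple orbits, these powers would
concentrate on finitely many circles. We rule this out by displacing the circles.

Several ingredients come from earlier work. The use of subadditivity in the
negative monotone case is due to Ginzburg and G\"urel~\cite{GG2}. Nilpotence of
local classes away from symplectically degenerate extrema appears
in~\cite{GG4,C}. The idea of comparing such an extremum with a simpler Hamiltonian
goes back to~\cite{H,G}, and was carried over to \emph{simple} Reeb orbits
in~\cite{GHHM}. We need it for multiply covered orbits as well, and this is the
main point of Proposition~\ref{prop:drop}. The Floer theory used for Theorem~A
extends the linking number filtration of~\cite{GS}, and the class of the principal
orbits is studied for divisor complements in~\cite{GP}.

Two questions are left open.

\smallskip
1. Theorem~A does not cover negative monotone bases that fail to be weakly
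monotone. We treat those only when Theorem~B applies. Can virtual techniques
remove this restriction?

\smallskip
2. Which Brieskorn manifolds with $\sum_j1/a_j>1$ have the Conley property?

\section{The mean action}\label{s:mean}

All coefficients are in $\Z_2$. On an exact symplectic manifold $(M,d\lambda)$ we
define $X_H$ by $d\lambda(X_H,\cdot)=-dH$. A one-periodic orbit $x$ has action
$\int x^*\lambda-\int H_t(x)\,dt$ and degree $|x|=n-\mu_{CZ}(x)$. The Floer
differential lowers the action and raises the degree by one. For a $C^2$-small
Morse function the degree is the Morse index.

\subsection{Two settings}
We treat the following situations in parallel.

\smallskip
(L) $M$ is the completion of a Liouville domain as in Theorem~B. Indices are
computed in the given trivialization, and all loops are called \emph{admissible}.

\smallskip
(P) $\Sigma\to B$ is as in Theorem~A. Let $\pi\colon E\to B$ be the line bundle
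with unit circle bundle~$\Sigma$, and identify $B$ with the zero section. Put
$\rho(w)=1+\pi|w|^2$, $M=E\setminus B$ and $\lambda=\rho\alpha_0$. Then $d\lambda$
extends to a symplectic form on~$E$ that restricts to $\omega$ on~$B$, and
$A\cdot B=-\omega(A)$ for $A\in\pi_2(E)=\pi_2(B)$. A loop in~$M$ is
\emph{admissible} if it is contractible in~$E$.

\smallskip
Only admissible orbits are used below. By~\eqref{eq:star} the image of
$(\omega,c_1)\colon\pi_2(B)\to\Z^2$ has rank at most one. So in setting~(P) one of
the following holds on $\pi_2(B)$:
$$
\text{(P1) }\ \omega=0,\qquad
\text{(P2) }\ c_1=-\kappa\omega\ \text{ with }\kappa>0,\qquad
\text{(P3) }\ c_1=0 .
$$
Let $D$ be a disc in~$E$ bounded by an admissible loop~$x$. In case~(P1) we use no
degrees, but the \emph{linking number} $D\cdot B$ of~$x$ is well defined. In the
other cases, note that $TM$ is the restriction of the bundle
$T^{\log}=\pi^*TB\oplus\C$ over~$E$. Let $\mu_D(x)$ be the index in a
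trivialization of $T^{\log}$ over~$D$. Then
$$
\mu_{CZ}(x)\,:=\,\mu_D(x)-2\kappa\,D\cdot B
$$
does not depend on~$D$, where $\kappa=0$ in case~(P3). For this real-valued
grading the fibres of~$\Sigma$ have mean index $\mu_P=-2\kappa$.

Fix a generic compatible almost complex structure $J_B$ on~$B$, and let
$S\subset B$ be the union of all non-constant $J_B$-holomorphic spheres. It is
empty in case~(P1), and by weak monotonicity also in case~(P2). In case~(P3) it is
covered by smooth images of countably many manifolds of dimension $\dim B-4$;
see~\cite{MS}. Let $J_E$ be the almost complex structure on~$E$ given by~$i$ on
the fibres and by~$J_B$ on the horizontal spaces.

Let $\alpha$ be any contact form for~$\xi$, and write $\lambda=r\alpha$ on the
convex end of~$M$. In setting~(P) we rescale $\alpha$ so that
$\{r\geq1\}\subset\{\rho>3\}$. A \emph{Hamiltonian of slope~$b$} is one that equals
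$br+\mathrm{const}$ for large~$r$, where $b>0$ is not a period of the Reeb flow.
In setting~(P) we also require it to vanish on $\{\rho\leq3\}$.

Floer complexes are defined by small non-degenerate perturbations. In setting~(P)
we fix the form of all data on $N=\{\rho\leq2\}$. There, the perturbed
Hamiltonians are $-\varepsilon(\rho-1)$ with small $\varepsilon>0$, the almost
complex structure is~$J_E$, and the Hamiltonian term of every Floer equation is
$\rho-1$ times a one-form on the domain. Outside~$N$ the data are generic and
domain-dependent, and of the usual form at infinity. \emph{We count only solutions
with image in~$M$.} The next lemma justifies this.

\begin{lemma}\label{lem:compact}
In setting~{\rm (P)}, consider a moduli space of dimension at most one of Floer
solutions in~$M$, possibly depending on parameters, whose domain is a sphere with
one output and some inputs. In case~{\rm (P3)} assume that the positive ones among
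the degrees of the inputs add up to at most~$2$. Then no Gromov--Floer limit
in~$E$ of such solutions meets~$B$.
\end{lemma}

\begin{proof}
Let $u_\nu$ be a sequence of solutions. Their energies are bounded because $M$ is
exact, and the maximum principle keeps them in a compact part of~$E$. The constant
orbits on~$B$ form a Morse--Bott family. A subsequence therefore converges to a
tree of Floer solutions and holomorphic spheres, in which adjacent Floer solutions
meet along an orbit in~$M$ or at a point of~$B$.

Over~$N$, a solution projects to a $J_B$-holomorphic map~$v$ and is a holomorphic
section of~$v^*E$ for a suitable connection. A component not contained in~$B$
hence meets $B$ in isolated points with positive winding numbers. A non-constant
sphere has $A\cdot B=-\omega(A)<0$, so it lies in~$B$. A Floer solution contained
in~$B$ is a possibly constant $J_B$-holomorphic sphere.

On an end converging to a point of~$B$, the map~$v$ extends over the puncture and
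the section has the form $e^{2\pi\varepsilon s}f(s+it)$ with $f$ holomorphic. Here
$s\to+\infty$ at an input and $s\to-\infty$ at an output. Since the section decays
and $0<\varepsilon<1$, its winding number around the puncture is at least~$1$ at an
input and at least~$0$ at an output. By a \emph{contact point} we mean an interior
point or an end at which a component not contained in~$B$ meets~$B$.

\smallskip
\textbf{Step~1: }\emph{Every contact point is mapped to~$S$.}

Consider the connected part of the limit that is mapped to~$B$ and contains the
given contact point. If it includes a non-constant sphere, the claim follows.
Otherwise it is mapped to a single point~$b$. For large~$\nu$, a small
neighbourhood of this part corresponds to a compact subsurface which $u_\nu$ maps
close to~$b$. As $u_\nu$ misses~$B$, the winding numbers along the boundary circles
add up to zero. But all of them are non-negative, and the circle on the side of the
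output surrounds an interior contact point or an input, so its winding number is
positive. This contradiction proves Step~1, and with it the lemma in cases (P1)
and~(P2).

\smallskip
\textbf{Step~2: }\emph{In case~{\rm (P3)} there are no contact points.}

Keep only the components that can be reached from the output without passing
through~$B$. Suppose that they have $p$ inputs on~$B$ and $q$ interior contact
points, where $p+q\geq1$. On $N\setminus B$ the structure $J_E$ is cylindrical.
After the factor $e^{2\pi\varepsilon s}$ is removed at the inputs, contact points
are punctures asymptotic to multiples of fibres of~$\Sigma$. For fixed winding
numbers, the linearized equation is a Cauchy--Riemann operator on the pull-back
of~$T^{\log}$, which extends over these punctures. Since $c_1(T^{\log})$ vanishes
on spheres, its index is the same as if the contact points were unconstrained
marked points.

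Each retained component has an output outside~$N$, where the data can be perturbed.
So these solutions are regular, and their evaluation at the contact points is
transverse to the maps covering~$S$; compare \cite[Section~6]{CM}. An interior
contact point adds two parameters, and by Step~1 every contact point imposes four
conditions. Let $\delta\leq1$ be the dimension of the original moduli space, and
let $x_i$, $i\in I$, be the inputs that were discarded. The retained configuration
then lies in a space of dimension at most
$$
\delta+\sum_{i\in I}|x_i|-4p-2q .
$$
If $p=0$, then $I$ is empty. If $p\geq1$, the sum is at most~$2$. In both cases the
dimension is at most $\delta-2<0$.
\end{proof}

In particular, no spheres bubble off. The usual constructions for exact
manifolds~\cite{Se,R} thus apply in setting~(P) too. They give Floer groups
$HF(H)$, continuation maps, pair-of-pants products and a ring
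$SH=\varinjlim HF(H)$, which does not depend on~$\alpha$. In case~(P1) everything
is graded by the linking number. In case~(P3) we shall use cohomology only in
degrees at most~$1$, and multiply only classes of degree~$0$.

\subsection{Spectral invariants}
Let $0\neq a\in SH$ lie in the image of $HF(H)$. We denote by $c(a,H)$ the lowest
action level at which some preimage of~$a$ is represented by a cocycle. For
degenerate~$H$ this is defined as a limit over perturbations. The standard energy
estimates, see \cite{Sch,FS}, give the following.
\begin{itemize}
\item[(S1)] $c(a,H)$ lies in the action spectrum $\Spec(H)$, a compact nowhere
dense set.
\item[(S2)] $c(a,K)-c(a,H)\leq\int_0^1\max(H_t-K_t)\,dt$ if $H$ and $K$ have the
same slope.
\end{itemize}
Hence $c(a,H)$ depends only on the homotopy class $\tf$, with fixed slope and
endpoints, of the path generated by~$H$. We also write it as $c(a,\tf)$.
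\begin{itemize}
\item[(S3)] $c(aa',\tf\tilde\psi)\leq c(a,\tf)+c(a',\tilde\psi)$ whenever both
sides are defined.
\end{itemize}

Let $SH_{\leq T}$ be the Floer group for a slope slightly larger than~$T$. We use
it only when the periods of admissible Reeb orbits form a discrete set. Let $c(a)$
be the least $T\geq0$ such that $a$ comes from~$SH_{\leq T}$. It is zero or a
period. Since products add slopes, $c(aa')\leq c(a)+c(a')$.

\begin{definition}
The \emph{mean action} of a class $s\in SH$ that is not nilpotent is
$$
c_m(s)\,=\,\lim_{k\to\infty}\frac{c(s^k)}{k}\,=\,\inf_{k\geq1}\frac{c(s^k)}{k}.
$$
\end{definition}

Clearly $c_m(s^k)=k\,c_m(s)$. We call a Hamiltonian $H=h(r)$ \emph{radial} if it
vanishes outside $\{r>1\}$, if $h''>0$ on $(1,2)$, and if $h'=b$ on $[2,\infty)$,
where no multiple of~$b$ is a period. A Reeb orbit of period $T<b$ gives a circle
of fixed points at the radius where $h'(r)=T$. Its action
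$h^*(T)=rh'(r)-h(r)$ is continuous and strictly increasing in~$T$, and
$h^*(0)=0$. The orbits of action at most $h^*(T)$ span a subcomplex that
computes~$SH_{\leq T}$. Therefore, if $c(s)<b$,
\begin{equation}\label{eq:radial}
c(s^k,kH)\,=\,k\,h^*\big(c(s^k)/k\big).
\end{equation}

\subsection{Leading terms}
Let $\varphi$ be the time-one map of~$H$. Let $Z$ be a compact connected manifold
of fixed points along which the conjugacy class of $d\varphi$ is constant, and
which is isolated in $\Fix(\varphi^k)$ for every~$k$. We use the following standard
facts on local Floer cohomology; see \cite{F,G,M} for the groups and \cite{C,ShZ}
for the product.
\begin{itemize}
\item[(F1)] For each $k$ there is $\hbar>0$ such that, for all sufficiently small
perturbations, a Floer cylinder for $\varphi$ or~$\varphi^k$, or a $k$-fold product
solution, with an input near~$Z$ either stays near~$Z$ or has energy at
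least~$\hbar$.
\item[(F2)] The solutions of small energy define a group $HF(Z,\varphi)$ and a
product $HF(Z,\varphi)^{\otimes k}\to HF(Z,\varphi^k)$. These depend only on the
germ of~$\varphi$ along~$Z$. They are invariant under deformations during which $Z$
stays uniformly isolated in $\Fix(\varphi^k)$.
\item[(F3)] For the flow of a $C^2$-small autonomous function, the local Floer
complex is the local Morse complex.
\end{itemize}
Here products are defined with a Hamiltonian connection that is flat before
perturbation. Fact (F1) holds for~$Z$ for the same reason as for a point: if the
energy and the perturbation tend to zero, then the covariant derivative tends to
zero uniformly, so the solution cannot leave an isolating neighbourhood.

\begin{definition}
The \emph{defect} of a generator $x$ near~$Z$ is $n-\mu_{CZ}(x)+\Delta(Z)$, where
both indices are computed in the same trivialization.
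\end{definition}

The defect does not depend on the trivialization, so it grades $HF(Z,\varphi)$ in
all our settings. It is additive under local products, and by~\eqref{eq:index} it
lies in $[0,2n]$. This has two consequences. First, \emph{a local class with no
component of defect zero is nilpotent}. Second, whenever degrees are defined,
\begin{equation}\label{eq:degree}
-\Delta(Z)\,\leq\,|x|\,\leq\,2n-\Delta(Z).
\end{equation}

Suppose that $c$ is isolated in $\Spec(H)$ and that the fixed points of action~$c$
form finitely many manifolds~$Z$ as above. A cocycle of action at most~$c$ then has
a \emph{leading term} $e\in\bigoplus_Z HF(Z,\varphi)$. By~(F1), its $k$-th power is
a local cocycle representing~$e^k$ plus terms of action at most $kc-\hbar$. Here
and below we suppress errors in the action that tend to zero with the perturbation.
If $e^k=0$, subtracting the differential of a local cochain lowers the action of
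the $k$-th power to at most $kc-\hbar$.

For radial Hamiltonians this defines the leading term of a class
in~$SH_{\leq T}$. It vanishes exactly if the class comes from a smaller period. The
exact sequences of the action filtration give the following.
\begin{itemize}
\item[(F4)] If $c(a)=T>0$, then every lift of $a$ to $SH_{\leq T}$ has a non-zero
leading term.
\item[(F5)] If the local groups of all periods larger than~$T$ vanish in degree
$j-1$, then $SH^j_{\leq T}\to SH^j$ is injective. A class in $SH^j_{\leq T}$ with
non-zero leading term then has an image $a\neq0$ with $c(a)=T$.
\end{itemize}

\section{Reeb flows with finitely many simple orbits}\label{s:finite}

In this section we assume that only finitely many simple closed Reeb orbits
of~$\alpha$ have an admissible iterate. For a radial Hamiltonian, the fixed points
of positive action then form finitely many circles, and each of them is isolated
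for all iterates.

\subsection{Minimal circles}
We call such a circle $Z$ \emph{minimal} if $HF(Z,\varphi)$ is non-zero in defect
zero. The underlying Reeb orbit may be multiply covered.

We shall use generating functions on a round tube about the circle $\R v/\Z v$ in
$\R^{2n}/\Z v$. A function $F$ with small Hessian \emph{generates} the symplectic
map $\varphi_F$ defined by
$$
\varphi_F(z)-z\,=\,X_F(m),\qquad m=\tfrac12\big(z+\varphi_F(z)\big).
$$
Its fixed points are the critical points of~$F$. Every symplectic map that fixes
the circle pointwise and is $C^1$-close to the identity has such a generating
function near the circle. Differentiating the defining equation gives two familiar
facts.
\begin{itemize}
\item[(G1)] The isotopy $\varphi_{F_\tau}$ has the Hamiltonian whose value at
$\varphi_{F_\tau}(z)$ is $\partial_\tau F_\tau(m)$.
\item[(G2)] The function $z\mapsto\int_{[z,\varphi_F(z)]}\lambda-F(m)$ is a
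primitive of $\varphi_F^*\lambda-\lambda$. Hence the action of a fixed point~$z$ is
$\mathrm{const}-F(z)$. The constant is unchanged by compactly supported
deformations of~$F$.
\end{itemize}

\begin{lemma}\label{lem:minimal}
Let $Z$ be a minimal circle.
\begin{itemize}
\item[{\rm (i)}] For every small $\epsilon>0$ there are symplectic coordinates
near~$Z$, with values in some $\R^{2n}/\Z v$, in which $\varphi=\varphi_F$, where
$\|\Hess F\|\leq\epsilon$, $F=0$ on~$Z$, and $F>0$ off~$Z$.
\item[{\rm (ii)}] A non-zero class $e\in HF(Z,\varphi)$ of defect zero satisfies
$e^k\neq0$ for all~$k$.
\end{itemize}
\end{lemma}

\begin{proof}
Since equality occurs in~\eqref{eq:index}, the map $d\varphi$ is unipotent
along~$Z$. It preserves the splitting
$TM|_Z=\langle R,\partial_r\rangle\oplus\xi$, where $R$ is the Reeb field. On the
first summand it is the shear $\partial_r\mapsto\partial_r+h''R$. This is close to
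the identity in the frame $(LR,L^{-1}\partial_r)$ when $L$ is large.

Let $\Phi_t$, $0\leq t\leq T_0$, be the linearized Reeb flow on~$\xi$ along the
underlying simple orbit. Put $P=\Phi_{T_0}$, so that $d\varphi|_\xi=P^l$ at the
starting point, for some~$l$. In the Jordan decomposition $P=P_s\exp Y$, the factor
$P_s$ has finite order, and $Y$ is a nilpotent element in the Lie algebra of the
centralizer of~$P_s$ in the symplectic group. This centralizer is reductive. By the
Jacobson--Morozov theorem it conjugates~$Y$ to arbitrarily small multiples of
itself. Hence there is a $P_s$-invariant compatible complex structure for which $Y$
is as small as we wish. Transport it along the orbit by $\Phi_t\exp(-tY/T_0)$. The
result closes up, because the monodromy is~$P_s$. In any unitary frame for this
complex structure, $d\varphi|_\xi$ is at every point unitarily conjugate to
$\exp(lY)$, and hence close to the identity.

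The neighbourhood theorem for the isotropic submanifold~$Z$ provides coordinates
inducing these frames. On a thin tube we then have $\varphi=\varphi_F$ with
$F|_Z=0$ and $\|\Hess F\|\leq\epsilon$. The critical set of~$F$ is~$Z$.

Let $\psi_\tau$ be the composition of $\varphi_{(1-\tau)F}$ with the time-$\tau$
flow of~$F$, where $0\leq\tau\leq1$. Near~$Z$,
$$
|\psi_\tau^k(z)-z-kX_F(z)|\,\leq\,C_k\,\epsilon\,|X_F(z)| ,
$$
with a constant $C_k$ depending only on~$k$. If $C_k\epsilon<1$, then $Z$ is
uniformly isolated in $\Fix(\psi_\tau^k)$. This remains true while we scale $F$
down. The linearizations along~$Z$ stay unipotent throughout. By (F2) and~(F3),
$HF(Z,\varphi)$ is the local Morse cohomology of~$F$ at~$Z$, and the defect is the
Morse degree. The latter group is non-zero in degree zero only if $F$ has a local
minimum along~$Z$. A nearby zero of~$F$ is then a critical point, so it lies
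on~$Z$. This proves~(i).

For~(ii), fix $k$ and choose $\epsilon$ with $C_k\epsilon<1$. By~(F2) we may
compute $e^k$ with a $C^2$-small Morse perturbation~$F'$ of~$F$ that has a unique
absolute minimum~$p$. The class~$e$ is the sum of the local minima. A product
solution with inputs $p_1,\ldots,p_k$ and output~$p$ has energy
$kF'(p)-\sum_iF'(p_i)\leq0$, so it is the constant solution at~$p$. The linearized
energy identity shows that the linearized operator there has no kernel. As its
index is zero, this solution is regular. Thus $p$ appears in~$e^k$ with coefficient
one. There are no generators of negative defect, so $e^k\neq0$.
\end{proof}

\subsection{Displaceability and the mean action}

\begin{lemma}\label{lem:disp}
Let $H$ be radial with path $\tf$, let $s\neq0$ come from $HF(H)$, and let $\Gamma$
be a finite union of circles of fixed points in $\{r>1\}$. Then there are a
neighbourhood $U$ of~$\Gamma$ and a constant~$C$ such that
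$c(s,\tilde g\tf)\leq C$ for every path~$\tilde g$ generated by a Hamiltonian
supported in~$U$.
\end{lemma}

\begin{proof}
Since $\dim M\geq4$, a generic Hamiltonian isotopy supported near~$\Gamma$ displaces
$\Gamma=\varphi(\Gamma)$ from itself. So there are a compactly supported
modification $H'$ of~$H$ and a neighbourhood~$U$ of~$\Gamma$ with
$\varphi'(U)\cap U=\emptyset$. If $\tilde g$ is supported in~$U$, then
$\tilde g\tf'$ has the same fixed points as~$\tf'$, with the same actions.
Shrinking $\tilde g$ to the constant path, we get
$c(s,\tilde g\tf')=c(s,\tf')$ from (S1) and~(S2). By~(S2) we can take
$C=c(s,\tf')+\max|H'-H|$.
\end{proof}

\begin{proposition}\label{prop:drop}
Let $s\in SH$ be a class that is not nilpotent, of degree zero in
case~{\rm (P3)}. If $c(s)>0$, then $c_m(s)<c(s)$.
\end{proposition}

\begin{proof}
Choose a radial Hamiltonian $H$ of slope larger than $c(s)$, with path~$\tf$. Put
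$c=c(s,\tf)=h^*(c(s))$. By~\eqref{eq:radial} it suffices to show that
\begin{equation}\label{eq:goal}
\lim_{k\to\infty}\tfrac1k\,c(s^k,\tf^k)\,<\,c .
\end{equation}
Let $\Gamma$ be the union of the minimal circles of action~$c$, and take $U$ and
$C$ from Lemma~\ref{lem:disp}.

\smallskip
\textbf{Step~1: }\emph{We flatten $\varphi$ near~$\Gamma$.}

Near each circle $Z\subset\Gamma$ write $\varphi=\varphi_F$ as in
Lemma~\ref{lem:minimal}\,(i). Let $V_\delta$ be the closed tube of radius~$\delta$
about~$Z$. Take $\delta$ so small that the tubes $V_{4\delta}$ are disjoint, lie
in~$U$, and contain no other fixed points. Choose cut-off functions $\beta,\gamma$
with values in $[0,1]$ such that $\beta=1$ on $V_{2\delta}$ and $\gamma=1$
on~$V_\delta$, supported in the interiors of $V_{3\delta}$ and $V_{2\delta}$
respectively. For $0<\eta<\inf_{V_{3\delta}\setminus V_\delta}F$ set
$$
F_0\,=\,(1-\beta)F+\eta\beta,\qquad F_1\,=\,F_0-\eta\gamma .
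$$
Then
\begin{equation}\label{eq:flat}
F_0\geq\eta\ \text{ on }V_{3\delta},\qquad
F_0=\eta\ \text{ on }V_{2\delta},\qquad
F_1\leq F .
\end{equation}
On $V_{3\delta}$ we have $F=O(\epsilon\delta^2)$ and $dF=O(\epsilon\delta)$, and we
can arrange that $d^j\beta=O(\delta^{-j})$ for $j=1,2$. Hence
$\Hess((1-\beta)F)=O(\epsilon)$, with a universal constant. Choosing $\epsilon$,
$\delta$ and $\eta$ small, in this order, we make the Hessians of all convex
combinations of $F,F_0,F_1$ small. For each such combination~$F'$, the maps
$m\mapsto m\pm\frac12X_{F'}(m)$ are embeddings that do not depend on~$F'$
outside~$V_{3\delta}$. So $\varphi_{F'}$ extends by~$\varphi$ to a diffeomorphism
of~$M$. Appending the linear deformations from $F$ to $F_0$ and to~$F_1$ to the
path~$\tf$, we obtain paths $\tf_0$ and~$\tf_1$. If $\Gamma$ is empty, both
equal~$\tf$.

\smallskip
\textbf{Step~2: }\emph{We have
$\lim_{k\to\infty}\frac1k\,c(s^k,\tf_0^k)<c$.}

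By~(G2), a critical point $z$ of $F'=(1-\tau)F+\tau F_0$ is a fixed point of action
$c-F'(z)\leq c$. All other fixed points keep their actions. The spectrum therefore
has a fixed gap above~$c$ during this deformation, and (S1) and~(S2) give
$c(s,\tf_0)\leq c$.

Suppose that $c(s,\tf_0)=c$. By~\eqref{eq:flat}, the fixed points of $\varphi_0$ in
the tubes have action at most $c-\eta$. So $c$ is isolated in the spectrum
of~$\tf_0$, and the fixed points of action~$c$ form circles that are not minimal.
Near these circles $\varphi_0=\varphi$. The leading term of a cocycle of action~$c$
representing~$s$ has no component of defect zero, and is hence nilpotent. It
follows that $c(s^k,\tf_0^k)<kc$ for some~$k$. If $c(s,\tf_0)<c$, this holds with
$k=1$. In both cases Step~2 follows from~(S3).

\smallskip
\textbf{Step~3: }\emph{We prove~\eqref{eq:goal}.}

By~\eqref{eq:flat}, the map $\varphi_0$ is the identity on the tubes~$V_{2\delta}$.
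Moreover $\tf_1=\tf_0\tilde g$, where $\tilde g$ is generated by a Hamiltonian
supported in these tubes. Hence $\tilde g$ commutes with~$\tf_0$, and
$\tf_1^k=\tf_0^k\tilde g^k$.

Since $F_1\leq F$, fact~(G1) shows that $\tf_1$ is the product of~$\tf$ and a path
generated by a non-positive Hamiltonian. Such paths are closed under products and
conjugation, so the same relation holds between $\tf_1^k\tf$ and~$\tf^{k+1}$. Now
(S2), (S3) and Lemma~\ref{lem:disp} yield
$$
c(s^{k+1},\tf^{k+1})\,\leq\,c(s^{k+1},\tf_0^k\tilde g^k\tf)
\,\leq\,c(s^k,\tf_0^k)+c(s,\tilde g^k\tf)\,\leq\,c(s^k,\tf_0^k)+C .
$$
Dividing by~$k$ and using Step~2, we obtain~\eqref{eq:goal}.
\end{proof}

\subsection{Consequences for symplectic cohomology}

\begin{corollary}\label{cor:finite}
Under the assumption of this section the following hold.
\begin{itemize}
\item[{\rm (i)}] In cases {\rm (L)} and {\rm (P3)}, the space $SH^0$ is
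finite-dimensional.
\item[{\rm (ii)}] In cases {\rm (L)} and {\rm (P2)}, every class of degree $d>0$ is
nilpotent.
\item[{\rm (iii)}] In case {\rm (P1)}, every class of linking number one is
nilpotent.
\end{itemize}
\end{corollary}

\begin{proof}
Among the admissible iterates of one simple orbit, the mean index and the linking
number are proportional to the period.

(i) There is $T_*>0$ such that every admissible orbit of period larger than~$T_*$
has $\Delta=0$ or $|\Delta|>2n+1$. By~\eqref{eq:degree}, the local groups of these
orbits vanish in degree~$-1$, and their classes of degree zero have defect zero.
Suppose that $SH^0$ is infinite-dimensional. Since $SH_{\leq T_*}$ is
finite-dimensional in degree zero, there is $s\in SH^0$ with $T=c(s)>T_*$. By~(F4),
a lift of~$s$ to $SH^0_{\leq T}$ has a non-zero leading term, which has defect
zero. All its powers are non-zero by Lemma~\ref{lem:minimal}\,(ii). Now (F5) gives
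$s^k\neq0$ and $c(s^k)=kT$ for all~$k$. This contradicts
Proposition~\ref{prop:drop}.

(ii) Suppose that $s\in SH^d$ is not nilpotent. For $kd>2n$ the class $s^k$ cannot
be represented by constant orbits. By (F4) and~\eqref{eq:degree}, $c(s^k)$ is then
the period of an orbit of mean index $-(kd-\delta_k)$, where
$0\leq\delta_k\leq2n$. Thus
$$
c(s^k)\,=\,\sigma_k\,(kd-\delta_k),
$$
where $\sigma_k>0$ is the ratio of the period to $|\Delta|$ for this orbit. The
numbers $\sigma_k$ belong to a finite set and converge to $c_m(s)/d$. So they equal
$c_m(s)/d$ for large~$k$. For such~$k$ we get
$0<c(s^k)\leq k\,c_m(s)=c_m(s^k)$. This contradicts Proposition~\ref{prop:drop},
applied to~$s^k$.

(iii) If $s$ has linking number one and is not nilpotent, then $c(s^k)$ is the
period of an orbit of linking number~$k$. Hence $c(s^k)/k$ belongs to a finite set
of positive numbers. For large~$k$ it equals its limit, so that
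$0<c(s^k)=c_m(s^k)$. Again this contradicts Proposition~\ref{prop:drop}.
\end{proof}

\section{Periodic Reeb flows}\label{s:periodic}

We now compute with a periodic Reeb flow, scaled so that its minimal common period
is~$1$. In setting~(P) this is the flow of~$\alpha_0$, and in setting~(L) it is the
flow in Theorem~B\,(iii). Except in case~(P1), put $d=-\mu_P\geq0$.

\begin{proposition}\label{prop:periodic}
\begin{itemize}
\item[{\rm (i)}] If $d=0$, then $SH^0$ is infinite-dimensional.
\item[{\rm (ii)}] If $d>0$, then some homogeneous class of positive degree is not
nilpotent.
\item[{\rm (iii)}] In case~{\rm (P1)}, some class of linking number one is not
nilpotent.
\end{itemize}
\end{proposition}

\begin{proof}
Let $H=h(r)$ be radial of slope larger than~$1$. The orbits of period~$1$ form a
copy $Z$ of~$\Sigma$. Near~$Z$, the map $\varphi$ is also the time-one map of
$h(r)-r$, which has a Morse--Bott minimum along~$Z$. This function can be scaled
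down while $Z$ stays isolated for all iterates. By (F2) and~(F3) there is a
non-zero class $e\in HF(Z,\varphi)$ of defect zero. The proof of
Lemma~\ref{lem:minimal}\,(ii) shows that $e^k\neq0$ for all~$k$.

In case~(P1), the orbits of period~$k$ are the only ones of linking number~$k$. So
$HF(Z,\varphi^k)$ is the whole part of~$SH$ of linking number~$k$, and (iii)
follows.

In the other cases an orbit of period~$T$ has mean index $-dT$, because one of its
iterates lies in a principal family. By~\eqref{eq:degree},
\begin{equation}\label{eq:band}
dT\,\leq\,|x|\,\leq\,dT+2n\qquad\text{for every generator $x$ of period $T\geq0$.}
\end{equation}
In particular $e^k$ has degree~$kd$, and no generator of larger period has degree
$kd-1$. As in~\cite{FSvK}, nothing is available to kill it. It remains to extend
powers of~$e$ to cocycles.

Let $T_0<1$ be the largest period below~$1$, or zero if there is none. A local
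cocycle representing~$e$ is a cochain $x_0$ for~$H$ whose differential
$\partial x_0$ involves only periods at most~$T_0$.

If $d=0$, we can improve this to $T_0=0$. Indeed, let $Z'$ be a Morse--Bott
component of period in $(0,1)$, which can occur only in setting~(L). Its generators
have degrees $\iota+j$, where $\iota$ is constant and $j\geq0$ is a Morse index. The
linearized Reeb flow along~$Z'$ has finite order and is not the identity, so
$\iota>0$ by the strict form of~\eqref{eq:index}. The integer $\iota$ is even,
because $(-1)^{|x|}$ is the sign of $\det(1-d\varphi)$ at~$x$ and the non-trivial
multipliers lie on the unit circle. So the local group of~$Z'$ vanishes in degree
one. Going down through the periods, we can therefore correct $x_0$ by terms of
lower action until $\partial x_0$ involves only constant orbits.

Next we square repeatedly. Let $\mu$ be the product from the complex of~$2^jH$ to
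that of~$2^{j+1}H$, and let $\mu_1$ be a chain homotopy between $\mu(x,y)$ and
$\mu(y,x)$. Since $H$ is autonomous, both are defined by Hamiltonian terms that are,
up to a small perturbation, $H$ times a closed one-form. So both respect the action
filtration. Put
$$
x_{j+1}\,=\,\mu(x_j,x_j)+\mu_1(x_j,\partial x_j).
$$
Over $\Z_2$ we find
$$
\partial x_{j+1}\,=\,\mu_1(\partial x_j,\partial x_j).
$$
In case~(P3) the input degrees in this computation add up to at most~$2$, as
Lemma~\ref{lem:compact} requires. By induction, $x_j$ has leading term $e^{2^j}$ at
period~$2^j$, and $\partial x_j$ has action at most $2^jh^*(T_0)$. Thus
$\partial x_j$ involves only periods at most~$2^jT_0$.

Let $d>0$. The cochain $\partial x_j$ has degree $2^jd+1$, while
by~\eqref{eq:band} its generators have degree at most $2^jdT_0+2n$. Hence
$\partial x_j=0$ for large~$j$. All powers of this cocycle have non-zero leading
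terms. By~\eqref{eq:band} and~(F5) they are non-zero in~$SH$. This proves~(ii).

Let $d=0$, and let $SH_+$ be the cohomology of the quotient by the constant orbits.
The cochains $x_j$ define classes in~$SH^0_+$. They are linearly independent,
because their leading terms have different periods and there are no generators of
degree~$-1$. In the exact sequence $SH^0\to SH^0_+\to SH^1_{\leq0}$ the last term
is finite-dimensional. This proves~(i).
\end{proof}

\section{Proofs of Theorems A and B and of Corollary C}

\textbf{Proof of Theorem~A. }
A simple Reeb orbit has an admissible iterate exactly if its projection has finite
order in~$\pi_1(B)$. Suppose that some contact form has only finitely many such
orbits. Then Corollary~\ref{cor:finite} applies to the ring~$SH$ of setting~(P).
This ring can also be computed with~$\alpha_0$, for which $d=2\kappa$. In cases
(P3), (P2) and~(P1), parts (i), (ii) and~(iii) of
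Proposition~\ref{prop:periodic}, respectively, contradict the same parts of
Corollary~\ref{cor:finite}.
\hfill$\square$

\medskip
\textbf{Proof of Theorem~B. }
Cases (i) and~(ii) follow from Corollary~\ref{cor:finite} in setting~(L). In
case~(iii), Proposition~\ref{prop:periodic} shows that (i) holds if $\mu_P=0$ and
that (ii) holds if $\mu_P<0$.
\hfill$\square$

\medskip
\textbf{Proof of Corollary~C. }
Let $f$ be weighted homogeneous of degree~$D$, with positive integer weights
$w_0,\ldots,w_n$ and an isolated singularity. Its link is connected since
$n\geq2$, and the weighted circle action is a periodic Reeb flow on it. The Milnor
fibre is a Liouville filling, and the residue form
$dz_0\wedge\ldots\wedge dz_n/df$ trivializes its canonical bundle. On $f^{-1}(0)$
this form has weight $\sum_jw_j-D$ under the circle action. Hence $\mu_P$ is a
positive multiple of $\sum_jw_j-D$, and Theorem~B\,(iii) applies when
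$D\geq\sum_jw_j$. For a Brieskorn manifold we take $D=\lcm_ja_j$ and $w_j=D/a_j$,
and the condition becomes $\sum_j1/a_j\leq1$.
\hfill$\square$

\end{document}
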